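# Exact controllability of two-dimensional Boussinesq flows by boundary heating alone

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Boussinesq system in a bounded, simply connected Lipschitz domain of the plane. The walls are no-slip, and the only control is the Robin datum of the temperature. For every Prandtl number outside a set of Hausdorff dimension zero, and for Prandtl number one, every flow can be brought exactly to rest in finite time. Small flows can be brought to rest in arbitrarily short time. For almost all Prandtl and Rayleigh numbers, the Rayleigh–Bénard conduction state can also be reached exactly. For all parameters it can be reached asymptotically, at an exponential rate. In a disc, the exceptional Prandtl numbers are dense and uncountable.

## 1. Introduction

Throughout, $\Omega\subset\mathbb R^2$ is a bounded, simply connected Lipschitz domain with boundary $\Gamma$, and $p,\gamma>0$. We consider

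$$
\begin{aligned}
&\partial_ty-p\Delta y+(y\cdot\nabla)y+\nabla\pi=\theta e_2,\qquad \operatorname{div}y=0 &&\text{in }\Omega,\\
&\partial_t\theta-\Delta\theta+y\cdot\nabla\theta=0&&\text{in }\Omega,\\
&y=0,\qquad \partial_n\theta+\gamma\theta=u&&\text{on }\Gamma .
\end{aligned}\tag{1.1}
$$

Initial states $(y_0,\theta_0)$ are in $L^2$, with $y_0$ divergence free and tangent to $\Gamma$.

Up to scaling and rotation, and without volume forces, this is the system whose optimal control on convex polygons is analysed by Gong, Liang, Luo and Ye [1]. The Prandtl number $p$ is their $\nu/\chi$. We address the question behind such optimization problems: can heating and cooling the walls actually steer the fluid?

The motionless equilibria of (1.1) are

$$y=0,\qquad \bar\theta=\theta_*-Rx_2,\qquad \bar u=\partial_n\bar\theta+\gamma\bar\theta\qquad(\theta_*,R\in\mathbb R).$$

The case $R=0$ is the isothermal rest state. For $R>0$ the fluid is heated from below, $R/p$ is the Rayleigh number, and the equilibrium is unstable when $R$ is large.

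### Results

**Theorem 1 (exact controllability).** There is a set $\mathcal E\subset(0,\infty)$, and for each $p\notin\mathcal E$ a set $\mathcal E_p\subset\mathbb R\setminus\{0\}$, all of Hausdorff dimension zero, with the following property. Suppose that $p\notin\mathcal E$ and $R\notin\mathcal E_p$, or that $(p,R)=(1,0)$.

(a) There is $C$ such that, whenever $0<T\le1$ and $\delta:=\|(y_0,\theta_0-\bar\theta)\|_{L^2}\le e^{-C/T^4}$, some control with $\|u-\bar u\|_{L^\infty}\le e^{C/T^4}\delta$ gives
$$y(T)=0,\qquad\theta(T)=\bar\theta .$$
The same holds for the linearized system without the smallness condition.

(b) Every initial state can be steered exactly to $(0,\bar\theta)$ in finite time by a bounded control. If $R\le0$, then $\|u-\bar u\|_{L^\infty}$ can be taken arbitrarily small.

In particular, for almost every Prandtl number, every flow can be stopped under the box constraints $u_a\le u\le u_b$ of [1], provided $u_a<0<u_b$.

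**Theorem 2 (all parameters).** For every $p>0$, every $R\in\mathbb R$ and every initial state, there is a bounded control for which $(y,\theta)\to(0,\bar\theta)$ exponentially in $L^2$.

**Theorem 3 (exceptions occur).** Let $\Omega$ be a disc and $R=0$. For all $p$ in a dense $G_\delta$ subset of $(0,\infty)$, the linearized system is not null controllable in any time, and the nonlinear conclusion of Theorem 1(a) fails.

### Previous work

Fursikov and Imanuvilov [2] proved local exact controllability with boundary controls on both velocity and temperature. With an *interior* heat source as the only control, local null controllability in two dimensions is due to Fernández-Cara, Guerrero, Imanuvilov and Puel [3] and to Carreño [4]. Hernández-Santamaría [5] recently obtained the cost $e^{C/T}$. Interior heat sources also give global approximate controllability on the torus and in a slip channel [6]. These results do not yield a control for (1.1), because extending the domain produces a boundary control on the velocity as well.

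For boundary heating alone, the best controllability result I know is due to Le Balc'h [7]. He proved *approximate* controllability of the *linearized* system at rest in a periodic channel, modulo the zero Fourier mode, for $p>1$ outside a countable set. He left open linear null controllability and nonlinear stabilization, and he expected exceptional parameters to exist. Theorems 1–3 answer the corresponding questions for closed containers.

The stabilization theorems of Lasiecka, Priyasad and Triggiani [8] and of Krstic and Lavretsky [9] use velocity actuation. The latter treats a horizontal layer at all Rayleigh and Prandtl numbers. Purely thermal feedback in a layer has been studied by linear analysis and computation [10].

A similar difficulty occurs for coupled heat equations with one boundary control. In one dimension, controllability depends on arithmetic properties of the diffusivities [11]. The higher-dimensional results I know use equal diffusivities or a product geometry [12].

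Our control acts on all of $\Gamma$, so we do not recover the one-wall result of [7]. We certify no individual value of $p$ other than $1$ in Theorem 1, and we do not claim that the exponent $4$ is optimal.

### Method

There are two main steps. First, an adjoint temperature that is nearly invisible on $\Gamma$ is nearly the vertical component of a second no-slip Stokes flow (Section 4). We must therefore distinguish two Stokes flows with different viscosities from one observation.

Second, for most parameters, a Kalman determinant at frequencies $\le k$ is at least about $\exp(-k^{3/2})$. Used directly, this is too weak for null controllability. We show that one very small singular value would force about $k^{3/4}$ small ones. This improves the bound on the smallest singular value to about $\exp(-k^{3/4})$, which parabolic smoothing can absorb (Section 3).

## 2. Preliminaries

We write $\|\cdot\|$ and $(\cdot,\cdot)$ for the $L^2$ norm and product, and also use $\|\cdot\|$ for norms of pairs and operators. Functions on $\Omega$ are extended by zero, and spaces are complexified when needed. Constants $C$ may depend on $\Omega,p,R,\gamma$.

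### 2.1. Linearization

From now on $\theta,u$ denote deviations from $\bar\theta,\bar u$, and $Z=(y,\theta)$. Then $Z$ solves (1.1) with $Ry_2$ on the right of the heat equation. Call this system $(N_R)$. Removing the two transport terms gives the linear system $(L_R)$. By the usual Galerkin argument, both have unique weak solutions in $C_tL^2\cap L^2_tH^1$.

Let $Z$ solve $(N_{R'})$ and $Z_{\rm lin}$ solve $(L_R)$, with the same data $Z_0,u$. Put $M=\|Z_0\|+\|u\|_{L^\infty}$. For $t,R,R'$ in bounded sets,

$$\|Z(t)\|\le CM,\qquad \|Z(t)-Z_{\rm lin}(t)\|\le C\big(M^2+|R-R'|M\big).\tag{2.1}$$

Indeed, the transport terms cancel in the energy identity, so $Z$ is $O(M)$ in $L^\infty_tL^2\cap L^2_tH^1\subset L^4_{t,x}$. The transport terms are then $O(M^2)$ in the dual of $L^2_tH^1$, and the linear energy estimate gives (2.1).

If $R\le0$ and $u=0$, all solutions of both systems decay exponentially. For $R<0$, use the energy $|R|\|y\|^2+\|\theta\|^2$. For $R=0$, estimate first $\theta$ and then $y$.

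### 2.2. Stream functions

Write velocities as $(-\partial_2\Phi,\partial_1\Phi)$. The velocity space becomes $H=H^1_0(\Omega)$, with norm $|\Phi|=\|\nabla\Phi\|$. The Stokes operator $A$ is the positive self-adjoint operator on $H$ with form domain $H_0^2(\Omega)$ and $|A^{1/2}\Phi|=\|\Delta\Phi\|$. Let $H_J$ be its spectral subspace for an interval $J$.

Let $B$ be the orthogonal projection of $L^2(\Omega)$ onto the harmonic functions, which form the orthogonal complement of $\Delta H_0^2$. The formula $(\Delta A^{-1}F,\Delta\Psi)=-(F,\Delta\Psi)$, for $\Psi\in H^2_0$, extends $A^{-1}$ to a bounded map $L^2\to H_0^2$. It gives

$$-\Delta A^{-1}F=F-BF,\qquad A^{-1}(-\Delta w)=w,\qquad B\Delta w=0\qquad(w\in H^2_0).\tag{2.2}$$

Let $L$ be $-\Delta$ with the homogeneous Robin condition, and let $\partial_1^*:L^2\to H$ be the adjoint of $\partial_1:H\to L^2$. The adjoint of $(L_R)$, with time reversed, is

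$$v'+\mathcal Lv=0,\qquad v=(\Phi,\psi),\qquad \mathcal Lv=(pA\Phi-R\partial_1^*\psi,\;L\psi-\partial_1\Phi).$$

In $H\times L^2$ we have the duality identity

$$\langle Z_{\rm lin}(T),v(0)\rangle=\langle Z_0,v(T)\rangle+\int_0^T\!\!\int_\Gamma u(t)\,\psi(T-t).\tag{2.3}$$

### 2.3. The Stokes operator

We use two published results.

- The Dirichlet Laplacian of a bounded planar Lipschitz domain has $\frac{|\Omega|}{4\pi}\lambda+O(\sqrt\lambda\log\lambda)$ eigenvalues $\le\lambda$. This is Courant's estimate; see [13].
- If $f\in L^2(\mathbb R)$ is supported in a fixed bounded interval, then $\|f\|\le e^{C\rho}\|\hat f\|_{L^2(|\xi|\ge\rho)}$ for $\rho\ge1$ (Nazarov [14]). Applying this in $x_1$ gives the same inequality for functions supported in $\overline\Omega$.

We also use a Rellich inequality. If $f\in H^2(\mathbb R^2)$ is supported in a fixed disc, then

$$\|\nabla f\|\le C\|(\Delta+\lambda)f\|\qquad\text{for all }\lambda\in\mathbb R.\tag{2.4}$$

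It follows from $\operatorname{Re}(-(\Delta+\lambda)f,\;x\cdot\nabla f+f)=\|\nabla f\|^2$ and Poincaré's inequality.

**Lemma 4.** There are $c_0,C_0>0$ such that the following hold for $\lambda\ge2$.

(a) $\dim H_{[0,\lambda]}=\frac{|\Omega|}{4\pi}\lambda+O(\sqrt\lambda\log\lambda)$.

(b) $|\Phi|\le C\lambda\|B\Phi\|$ for $\Phi\in H_{[\lambda,\lambda+c_0\sqrt\lambda]}$.

(c) $|\Phi|\le e^{C\sqrt\lambda}\max_{0\le i\le \nu}\|BA^i\Phi\|$ for $\Phi\in H_{[0,\lambda]}$, where $\nu=\lceil C_0\sqrt\lambda\rceil$.

*Proof.* (a) On $H_{[0,\lambda]}$ we have $|\Phi|^2\le\|\Phi\|\|\Delta\Phi\|\le\sqrt\lambda\,\|\Phi\||\Phi|$. By min–max, the dimension is at most the Dirichlet count.

For the lower bound, take a square $Q$ of side $s\ge\lambda^{-1/2}$. Its Dirichlet eigenfunctions with eigenvalue $\le\lambda$ span a space of dimension at least $s^2\lambda/4\pi-Cs\sqrt\lambda$. On this space $\|\Delta\Phi\|^2\le\lambda\|\nabla\Phi\|^2$. The normal derivative on each side is a sine polynomial with at most $s\sqrt\lambda/\pi$ terms. So at most $4s\sqrt\lambda/\pi$ linear conditions put $\Phi$ in $H^2_0(Q)$.

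Sum over the Whitney squares of $\Omega$ of side at least $\lambda^{-1/2}$. They omit area $O(\lambda^{-1/2})$, and there are $O(1/s)$ of each dyadic side $s$. Min–max gives the lower bound.

(b) Put $F=(A-\lambda)\Phi$. By (2.2), $-(\Delta+\lambda)\Phi=(1-B)F-\lambda B\Phi$, and $\|(1-B)F\|=|A^{-1/2}F|\le c_0|\Phi|$. Apply (2.4) and take $c_0$ small.

(c) We have $-\Delta A^i\Phi=A^{i+1}\Phi-BA^{i+1}\Phi$ on $\mathbb R^2$. Hence

$$\hat\Phi=|\xi|^{-2\nu}\widehat{A^\nu\Phi}-\sum_{i=1}^\nu|\xi|^{-2i}\widehat{BA^i\Phi}.$$

On $|\xi|^2\ge2\lambda$, the $L^2$ norm of the right side is at most $C2^{-\nu}|\Phi|+\max_i\|BA^i\Phi\|$. Apply Nazarov's inequality and $|\Phi|\le\sqrt\lambda\|\Phi\|$, and take $C_0$ large. ∎

## 3. Two Stokes systems with one observation

For $p\ne1$, define operators on $H\times H$ by

$$\mathcal A=\mathcal A_0-RK,\qquad \mathcal A_0(a,b)=(pAa,Ab),\qquad\mathcal B(a,b)=B(a-b),$$

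$$K(a,b)=(h,h),\qquad h=(1-p)^{-1}\partial_1^*\partial_1A^{-1}(a-b).$$

Note that $K\mathcal A_0$ extends to a bounded operator. For $(p,R)=(1,0)$, define instead

$$\mathcal A(a,b)=(Aa,Ab-Aa),\qquad\mathcal B(a,b)=Bb.$$

In both cases let $O_nX=(\mathcal B\mathcal A^iX)_{0\le i\le n}\in (L^2)^{n+1}$.

**Proposition 5.** There are sets $\mathcal E,\mathcal E_p$ as in Theorem 1 such that, for the parameters allowed there and all large integers $k$, there is a spectral projection $P_k$ of $\mathcal A$ with

$$\|\mathcal A^jP_k\|\le k^C(2k)^j\quad(j\ge0),\qquad\|\mathcal A^{-j}(1-P_k)\|\le jk^{C-j}\quad(j\ge1),\tag{3.1}$$

$$\|X\|\le\exp(k^{3/4}\log^Ck)\,\|O_{2m}X\|\qquad\text{for }X\in\operatorname{Ran}P_k,\quad m=\lceil k^{3/4}\rceil.\tag{3.2}$$

The inverse in (3.1) is taken on $\operatorname{Ran}(1-P_k)$.

We need a form of Cartan's minimum modulus estimate.

**Lemma 6.** Fix $S\ge1$. For each $k$, let $1\le Q_k\le k^C$, and let $\mathcal F_k$ be a family of at most $k^C$ Hilbert-valued holomorphic functions on $|s|<10S$. Suppose each $f\in\mathcal F_k$ satisfies $\|f\|\le e^{Q_k}$ everywhere, and $\|f(s_f)\|\ge e^{-Q_k}$ at some point $|s_f|\le S$. Then, for $s\in[-S,S]$ outside a set of Hausdorff dimension zero,

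$$\|f(s)\|\ge\exp(-Q_k\log^3k)\qquad\text{for all large }k\text{ and all }f\in\mathcal F_k .$$

*Proof.* Pairing with $f(s_f)/\|f(s_f)\|$, we may take $f$ scalar. By Jensen's formula it has $O(Q_k)$ zeros in $|s-s_f|<4S$. Divide by their Blaschke product for this disc. By Harnack's inequality, the quotient has modulus at least $e^{-CQ_k}$ on $|s-s_f|\le2S$.

Thus $|f(s)|\ge\exp(-CQ_k\log^2k)$ unless $s$ is within $e^{-\log^2k}$ of a zero. The points for which this exception occurs for infinitely many $k$ form a set of dimension zero, because $\sum_kk^Ce^{-\alpha\log^2k}<\infty$ for every $\alpha>0$. ∎

For a linear map $G$ on a $d$-dimensional Hilbert space, let $\operatorname{vol}G$ be the product of its singular values. It equals $\|Ge_1\wedge\dots\wedge Ge_d\|$ for any orthonormal basis. So Lemma 6 applies to the volumes of holomorphic families of maps.

*Proof of Proposition 5.* Put $n_k=\lceil\sqrt k\log k\rceil$.

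**Step 1: choice of $p$.** Let $R=0$, fix an integer $S\ge2$, and put $\lambda=S(k+2)$. Consider the spaces $H_J\times H_{J'}$ for intervals $J,J'\subset[0,\lambda]$. There are $O(k^4)$ of them, each of dimension $O(k)$. Call such a space *short* if $J,J'$ lie in $[k/S,\lambda]$ and have length at most $2S$. By Lemma 4(a), short spaces have dimension $O(\sqrt k\log k)$.

On each of these spaces,
$$O_n(a,b)=\big(BA^i(p^ia-b)\big)_{0\le i\le n}$$
is a polynomial in $p\in\mathbb C$. Its norm is at most $k^{Cn}$ for $|p|\le10S$ and $n\ge1$.

At $p=0$ we have $O_1(a,b)=(Ba-Bb,-BAb)$. On a short space, apply Lemma 4(b) first to $Ab$ and then to $a$. It shows that all singular values of $O_1$ are at least $k^{-C}$.

For a general space take $p=\lambda^{-2}$. Let $\nu$ be as in Lemma 4(c), and put $\varepsilon=\|O_{5\nu}(a,b)\|$. Then

$$\|BA^ib\|\le\varepsilon+C\lambda^{-4\nu}|a|\quad(4\nu\le i\le5\nu),\qquad \|BA^ia\|\le C\lambda^{3\nu}(\varepsilon+|b|)\quad(i\le\nu).$$

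Lemma 4(c), applied to $A^{4\nu}b$ and to $a$, gives

$$|b|\le e^{C\nu}(\varepsilon+\lambda^{-4\nu}|a|),\qquad|a|\le e^{C\nu}\lambda^{3\nu}(\varepsilon+|b|).$$

For large $k$ this implies $|a|+|b|\le k^{C\nu}\varepsilon$. Also $5\nu\le n_k$.

Apply Lemma 6 twice, with $Q_k=Ck^{1/2}\log^2k$ and with $Q_k=Ck^{3/2}\log^2k$. For $p\in[1/S,S]$ outside a set of dimension zero, and for all large $k$, we obtain

$$\operatorname{vol}O_1\ge\exp(-k^{1/2}\log^Ck)\quad\text{on every short space},\tag{3.3}$$

$$\operatorname{vol}O_{n_k}\ge\exp(-k^{3/2}\log^Ck)\quad\text{on every space }H_J\times H_{J'}.\tag{3.4}$$

Let $\mathcal E$ be the union over $S$ of the excluded sets, together with $\{1\}$.

**Step 2: choice of $R$.** Fix $p\notin\mathcal E$. The operator $\mathcal A_0$ has $O(\sqrt k\log k)$ eigenvalues in $[k-1,k+2]$. So for large $k$ we can choose $\rho_k\in[k,k+\frac12]$ at distance at least $k^{-2/3}$ from its spectrum. On the circle $|z|=\rho_k$,

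$$K(\mathcal A_0-z)^{-1}=z^{-1}K\mathcal A_0\big((\mathcal A_0-z)^{-1}-\mathcal A_0^{-1}\big)=O(k^{-1/3}).$$

For complex $R$ in any fixed disc and for large $k$, a Neumann series therefore gives

$$\|(\mathcal A-z)^{-1}\|\le2k^{2/3}\qquad(|z|=\rho_k).\tag{3.5}$$

Let $P_k$ be the Riesz projection for this circle. It is holomorphic in $R$ and has constant finite rank. Integrating $z^{\pm j}(\mathcal A-z)^{-1}$ over the circle proves (3.1).

Put $F_k=\operatorname{Ran}P_k$ and $E_k=\operatorname{Ran}(P_{k+1}-P_k)$. At $R=0$ these are spaces from Step 1, and $E_k$ is short. Apply Lemma 6 in the variable $R$, with base point $0$, to the volumes of

$$O_{n_k}P_k\big|_{F_k(R=0)}\qquad\text{and}\qquad O_1(P_{k+1}-P_k)\big|_{E_k(R=0)}.$$

The upper bounds come from (3.1), and the lower bounds at $0$ from (3.3)–(3.4). The projections multiply $d$-dimensional volumes by at most $k^{Cd}$.

We obtain a set $\mathcal E_p\not\ni0$ of dimension zero with the following property. For $R\notin\mathcal E_p$ and all $k\ge k_1(p,R)$, the bound (3.4) holds on $F_k$ and the bound (3.3) holds on $E_k$. Since $\dim E_k=O(\sqrt k\log k)$ and $\|O_1|_{E_k}\|\le k^C$, it follows that

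$$\|X\|\le\exp(k^{1/2}\log^Ck)\|O_1X\|\qquad(X\in E_k).\tag{3.6}$$

**Step 3: from the volume to the smallest singular value.** Fix such $p,R$. Write $\alpha\lesssim\beta$ for $\alpha\le\exp(k^{3/4}\log^Ck)\,\beta$.

Let $s_1\le\dots\le s_d$ be the singular values of $O_{n_k}$ on $F_k$. For large $k$ we have $m<d\le Ck$ and $s_d\le k^{Cn_k}$. Hence

$$s_{m+1}^{\,m+1}\,k^{Cn_kd}\ge\exp(-k^{3/2}\log^Ck),\qquad\text{so}\qquad s_{m+1}^{-1}\lesssim1 .$$

Let $X\in F_k$ and $\varepsilon=\|O_{2m}X\|$. By counting dimensions, there is a nonzero polynomial $q$ of degree at most $m$ such that $q(\mathcal A)X$ is orthogonal to the first $m$ right singular vectors. Normalize $q$ to be a product of factors $(z-\zeta)/(1+|\zeta|)$.

The coefficients of any subproduct $\tilde q$ have $\ell^1$ norm at most $1$. Since $n_k\le m$, we get

$$\|O_{n_k}\tilde q(\mathcal A)X\|\le\varepsilon,\qquad\|q(\mathcal A)X\|\le\varepsilon/s_{m+1}\lesssim\varepsilon.\tag{3.7}$$

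Split $F_k$ into the blocks $F_{k_1},E_{k_1},\dots,E_{k-1}$, and write $X=\sum_jX_j$ accordingly. The block projections have norm at most $k^C$. On every block,

$$\|Y\|\lesssim\|O_{n_k}Y\|.\tag{3.8}$$

This follows from (3.6) and, on the fixed block $F_{k_1}$, from the injectivity of $O_{n_{k_1}}$.

The blocks correspond to disjoint open regions of $\mathbb C$: a disc and annuli, bounded by the circles in (3.5). If $\zeta$ lies outside the region of a block, the maximum principle gives $\|(\mathcal A-\zeta)^{-1}\|\le k^C$ on that block. The identity $\zeta(\mathcal A-\zeta)^{-1}=\mathcal A(\mathcal A-\zeta)^{-1}-1$ then gives $(1+|\zeta|)\|(\mathcal A-\zeta)^{-1}\|\le k^C$ there.

Write $q=q_j\,q^{(j)}$, where $q_j$ collects the factors whose roots lie in region $j$. Then $q^{(j)}(\mathcal A)$ has an inverse of norm at most $k^{Cm}\lesssim1$ on block $j$. Every subproduct of $q(\mathcal A)$ has norm $\lesssim1$ on $F_k$.

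Projecting (3.7) onto block $l$ now gives $\|q_l(\mathcal A)X_l\|\lesssim\varepsilon$. For $l\ne j$, the polynomial $q_l$ divides $q^{(j)}$, so $\|q^{(j)}(\mathcal A)X_l\|\lesssim\varepsilon$. Therefore

$$\|O_{n_k}q^{(j)}(\mathcal A)X_j\|\le\|O_{n_k}q^{(j)}(\mathcal A)X\|+\sum_{l\ne j}\|O_{n_k}q^{(j)}(\mathcal A)X_l\|\lesssim\varepsilon .$$

By (3.8) and the bound on the inverse of $q^{(j)}(\mathcal A)$, we get $\|X_j\|\lesssim\varepsilon$. Summing over $j$ proves (3.2).

**Step 4: the case $(p,R)=(1,0)$.** Let $P_k$ be the orthogonal projection onto $H_{[0,k]}\times H_{[0,k]}$. Then (3.1) is immediate.

Let $X=(a,b)\in\operatorname{Ran}P_k$, $w=A^{-1}b$ and $\lambda\in\mathbb R$. On $\mathbb R^2$ we have $-\Delta w=b-Bb$. Let $w^\delta$ be the mollification of $w$ at scale $\delta=1/(2\sqrt k)$. Then

$$\|\Delta(w-w^\delta)\|\le\delta|b|+2\|Bb\|\le\tfrac12\|\Delta w\|+2\|Bb\|.$$

Applying (2.4) to $\nabla w^\delta$ therefore gives

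$$|A^{1/2}w|\le C|(A-\lambda)w|+C\sqrt k\,\|Bb\|.$$

Put $(f,g)=(\mathcal A-\lambda)X$. Then $(A-\lambda)w=a+A^{-1}g$, and so $|a|^2=(f,w)_H-(a,A^{-1}g)_H$. In the norm $\|X\|_*^2=|a|^2+|A^{-1/2}b|^2$, these relations give

$$\|X\|_*\le C\|A^{-1/2}(\mathcal A-\lambda)X\|_*+C\sqrt k\,\|\mathcal BX\|.\tag{3.9}$$

Suppose first that $a,b\in H_{[k^{2/3},k]}$. We argue as in Burq and Zworski [15]. Put
$$X(t)=e^{it\mathcal A}X=e^{itA}(a,\,b-itAa).$$
Let $\chi$ be a fixed bump function supported in $[-1,1]$, and let $\tau=C_1k^{-1/3}$. Apply (3.9) to the Fourier transform in $t$ of $\chi(t/\tau)X(t)$. Plancherel's theorem gives

$$\int\chi(t/\tau)^2\|X(t)\|_*^2\,dt\le\frac C{C_1^2}\int_{-\tau}^\tau\|X(t)\|_*^2\,dt+Ck\int_{-\tau}^\tau\|\mathcal BX(t)\|^2dt .$$

Since $\|X(t)\|_*^2$ is a nonnegative quadratic polynomial, the left side dominates $c\tau\sup_{|t|\le\tau}\|X(t)\|_*^2$. For $C_1$ large we get $\|X\|\le k^C\sup_{|t|\le\tau}\|\mathcal BX(t)\|$. As $k\tau=o(m)$, Taylor expansion to order $m$ has remainder at most $e^{-m}\|X\|$. Hence $\|X\|\le k^C\|O_mX\|$.

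For general $X$, let $q(z)=\prod(z-\lambda_j)^2$, taken over the eigenvalues $\lambda_j<k^{2/3}$ of $A$. Its degree is at most $m$. Applying (3.9) once for each linear factor gives
$$\|X\|\le k^{Cm}\big(\|q(\mathcal A)X\|+\|O_mX\|\big).$$
The previous case applies to $q(\mathcal A)X$, and (3.2) follows. ∎

## 4. The temperature as a second Stokes flow

In this section and the next, $p$ and $R$ are as in Theorem 1.

**Proposition 7.** For every $c>0$ there is $c'>0$ such that the following holds for all large $n$, with $\Lambda=\lceil n^{5/4}\rceil$. Suppose that $v_i=(\Phi_i,\psi_i)$, $0\le i\le n$, satisfy

$$\mathcal Lv_i=\Lambda v_{i+1}\quad(i<n),\qquad\|v_i\|_{H^2_0\times H^1}\le1,\qquad\|\psi_i\|_{L^1(\Gamma)}\le e^{-cn}.$$

Then $\|v_0\|_{H\times L^2}\le e^{-c'n}$.

*Proof.* Write $f\approx g$ in a given norm if the difference is at most $e^{-c''n}$ for large $n$, where $c''>0$ is independent of $i$ and of the sequence. This relation survives multiplication by $e^{o(n)}$. It also survives interpolation against bounds polynomial in $\Lambda$.

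Fix an open disc $D\supset\overline\Omega$, and put $\Omega'=D\setminus\overline\Omega$. Fix a bounded extension operator $H^2(\Omega')\to H^2(D)$. For $f\in H^2(D)$, let $f^\circ$ be $f$ minus the extension of $f|_{\Omega'}$. Then

$$f^\circ\in H_0^2(\Omega),\qquad\|f-f^\circ\|_{H^2(D)}\le C\|f\|_{H^2(\Omega')}.$$

**Step 1: removing the boundary values.** Green's formula gives, on $\mathbb R^2$,

$$-\Delta\psi_i=\Lambda\psi_{i+1}+\partial_1\Phi_i+\sigma_i,\qquad\langle\sigma_i,\zeta\rangle=-\int_\Gamma\psi_i(\gamma\zeta+\partial_n\zeta).\tag{4.1}$$

Put $g_i=(1-\Delta)^{-1}(\psi_i+\Lambda\psi_{i+1}+\partial_1\Phi_i)$ on $\mathbb R^2$. Extension by zero maps $H^1(\Omega)$ into $H^{1/4}(\mathbb R^2)$, so $\|g_i\|_{H^{9/4}}\le C\Lambda$.

The kernel of $(1-\Delta)^{-1}$ belongs to $W^{1,1}$, so $g_i\approx\psi_i$ in $L^1(\mathbb R^2)$. Both functions are $O(\Lambda)$ in $L^4$, so $g_i\approx\psi_i$ in $L^2(\mathbb R^2)$. In particular $g_i\approx0$ in $L^2(\Omega')$, and by interpolation in $H^2(\Omega')$. Consequently $g_i^\circ\approx\psi_i$ in $L^2$, and

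$$-\Delta g_i^\circ=\Lambda g_{i+1}^\circ+\partial_1\Phi_i+\eta_i\qquad(i\le n-2),$$

where $\eta_i$ is supported in $\overline\Omega$ and $\eta_i\approx0$ in $L^2$.

**Step 2: integrating horizontally.** Let $W_i$ and $r_i$ be the integrals of $g_i^\circ$ and $\eta_i$ in $x_1$, starting from $-\infty$. Then $W_i$ is $O(\Lambda)$ in $H^2(D)$ and in $L^\infty(\mathbb R^2)$, and

$$-\Delta W_i=\Lambda W_{i+1}+\Phi_i+r_i .$$

Moreover $|r_i(x)|\le\bar r(x_2):=\sum_j\int|\eta_j(s,x_2)|\,ds$. The function $\bar r$ has bounded support and is $\approx0$ in $L^2(\mathbb R)$.

We claim that $W_i\approx0$ in $H^2(\Omega')$ for $i\le n/2+1$. Outside $\overline\Omega$ we have $\partial_1W_i=0$. So there $W_i$ is locally an $H^2$ function of $x_2$ alone, with $-W_i''=\Lambda W_{i+1}+r_i$. For $i\le n/2+2$ and $l=\lfloor n/4\rfloor$, put

$$G=\sum_{j=0}^l2^{-j}\big(\sqrt\Lambda\,|W_{i+j}|+|W'_{i+j}|\big).$$

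Then
$$|G'|\le2\sqrt\Lambda\,G+C\Lambda^22^{-l}+2\bar r(x_2).$$

The exterior of $\overline\Omega$ is connected and satisfies a uniform cone condition. Hence every point of $\Omega'$ can be joined, within the exterior, to a point to the left of $D$ by a polygonal path with boundedly many segments of bounded length. Indeed, one segment reaches a fixed distance from $\Omega$, and compactness handles the rest.

To the left of $D$ we have $G=0$. Gronwall's inequality along the path loses a factor $e^{C\sqrt\Lambda}=e^{o(n)}$. So $G\approx0$ uniformly on $\Omega'$. The equation for $W_i''$ now proves the claim.

Set $w_i=W_i^\circ\in H_0^2$ and $U_i=\Lambda w_{i+1}+\Phi_i$. For $i\le n/2$ we have

$$\partial_1w_i\approx\psi_i,\qquad-\Delta w_i\approx U_i\qquad\text{in }L^2(\Omega).$$

By (2.2), this gives

$$w_i\approx A^{-1}U_i\ \text{ in }H^2_0,\qquad BU_i\approx0\ \text{ and }\ \psi_i\approx\partial_1A^{-1}U_i\ \text{ in }L^2.\tag{4.2}$$

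**Step 3: passing to $\mathcal A$.** Suppose $p\neq1$. Put $X_i=(a_i,b_i)$, where

$$a_i=\Phi_i,\qquad b_i=\Phi_i-(1-p)U_i=p\Phi_i-(1-p)\Lambda w_{i+1}.$$

The first component of $\mathcal Lv_i=\Lambda v_{i+1}$, together with (4.2), gives in $H$

$$pa_i=A^{-1}(\Lambda a_{i+1}+R\partial_1^*\psi_i),\qquad b_i\approx A^{-1}(\Lambda b_{i+1}+R\partial_1^*\psi_i).$$

Since $a_i-b_i=(1-p)U_i$, this says that $X_i\approx\mathcal A_0^{-1}(\Lambda X_{i+1}+RKX_i)=:Y_i$.

If $(p,R)=(1,0)$, put $X_i=(\Phi_i,U_i)$. Then $U_i\approx\Lambda A^{-1}(U_{i+1}+\Phi_{i+1})$, so $X_i\approx\Lambda\mathcal A^{-1}X_{i+1}=:Y_i$.

In both cases, for $i\le n/3$, we have $Y_i\in D(\mathcal A)$ and

$$\|Y_i\|\le\Lambda^C,\qquad d_i:=\mathcal AY_i-\Lambda Y_{i+1}\approx0,\qquad\mathcal BY_i\approx0 .$$

**Step 4: conclusion.** Apply Proposition 5 with $k=2\Lambda$, and write $P=P_k$, $P'=1-P$. Here $m=O(n^{15/16})$, so both $k^{Cm}$ and the constant in (3.2) are $e^{o(n)}$. For $i\le2m$ and $l=\lfloor n/4\rfloor$, the bounds (3.1) give

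$$P'Y_i=\Lambda^l\mathcal A^{-l}P'Y_{i+l}+\sum_{j=1}^l\Lambda^{j-1}\mathcal A^{-j}P'd_{i+j-1}\approx0,$$

$$\mathcal A^iPY_0=\Lambda^iPY_i+\sum_{j<i}\Lambda^j\mathcal A^{i-1-j}Pd_j\approx\Lambda^iY_i .$$

Thus $O_{2m}PY_0\approx0$. By (3.2), $PY_0\approx0$, and hence $X_0\approx0$. This gives $\Phi_0\approx0$ and $U_0\approx0$ in $H$. Finally $\psi_0\approx0$ in $L^2$ by (4.2). ∎

## 5. Proof of Theorem 1(a)

Let $v=(\Phi,\psi)$ solve the adjoint system, let $T\le1$, and put $\varepsilon=\|\psi\|_{L^1((0,T)\times\Gamma)}$.

**An interpolation inequality.** We first show that, for some $\sigma\in(0,1)$,

$$\|v(T)\|\le e^{C/T^4}\varepsilon^\sigma\|v(0)\|^{1-\sigma}.\tag{5.1}$$

We may assume $\|v(0)\|=1$ and $\varepsilon<1$. The operator $\mathcal L$ is a bounded perturbation of a positive self-adjoint operator. So $v$ is holomorphic on $|t-T|\le T/2$, with $\|v(t)\|_{H_0^2\times H^1}\le C/T$.

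The function $f(s)=T\psi(Ts)|_\Gamma\in L^1(\Gamma)$ is therefore holomorphic and bounded by $C$ on $|s-1|\le\frac12$. On $[\frac34,1]$ it is uniformly Lipschitz and its norm has integral at most $\varepsilon$. Hence $\|f\|\le C\sqrt\varepsilon$ on that segment. The two-constants theorem gives $\|f\|\le C\varepsilon^c$ on $|s-1|\le\frac13$, with an absolute $c>0$. By Cauchy's estimates,

$$\|\partial_t^iv(T)\|_{H_0^2\times H^1}\le\frac CT\,i!\Big(\frac3T\Big)^i,\qquad\|\partial_t^i\psi(T)\|_{L^1(\Gamma)}\le\frac CT\,\varepsilon^c\,i!\Big(\frac3T\Big)^i .$$

Take $n=\lfloor\log(1/\varepsilon)\rfloor$, or $n$ arbitrarily large if $\varepsilon=0$. Suppose $n\ge C_2T^{-4}$, with $C_2$ large. Then $\Lambda\ge3n/T$, so Proposition 7 applies to $v_i=(T/C)(\mathcal L/\Lambda)^iv(T)$ and gives (5.1). If $n<C_2T^{-4}$, then (5.1) follows from $\|v(T)\|\le C$.

**Linear controllability.** We use a telescoping argument, as in Miller [16]. Choose $q<1$ with $q^4>1-\sigma$, and put $t_j=q^jT$. Applying (5.1) on $(t_{j+1},t_j)$ gives

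$$\|v(t_j)\|\le\exp(CT^{-4}q^{-4j})\,\varepsilon^\sigma\|v(t_{j+1})\|^{1-\sigma}.$$

Iterate this inequality. Since $\sum_j(1-\sigma)^jq^{-4j}<\infty$ and $v$ is bounded, we obtain

$$\|v(T)\|\le e^{C/T^4}\|\psi\|_{L^1((0,T)\times\Gamma)} .$$

By (2.3) and the Hahn–Banach theorem, every $Z_0$ has a control with $\|u\|_{L^\infty}\le e^{C/T^4}\|Z_0\|$ and $Z_{\rm lin}(T)=0$.

**The nonlinear system.** We use the time-iteration form [5] of the method of Liu, Takahashi and Tucsnak [17]. Split $(0,T)$ into consecutive intervals of lengths $(1-q)q^jT$, now with $q^{-4}=3/2$. On interval $j$, apply to $(N_R)$ the linear null control of the current state. Let $\delta_j$ be the norm of that state.

Put $K_j=\exp(C_3T^{-4}(3/2)^j)$. For $C_3$ large, the control on interval $j$ is bounded by $K_j\delta_j$, and (2.1) gives $\delta_{j+1}\le K_j^3\delta_j^2$. If $\delta_0\le K_0^{-6}$, induction gives

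$$\delta_j\le K_j^{-6},\qquad K_{j+1}\delta_{j+1}\le K_j\delta_j .$$

The whole control is bounded by $K_0\delta_0$, and $Z(T)=0$ by continuity. ∎

## 6. Proofs of Theorem 2 and Theorem 1(b)

Now $p>0$ is arbitrary. For $R>0$, the operator $\mathcal L$ is self-adjoint for the norm $(|\Phi|^2+R\|\psi\|^2)^{1/2}$. It is bounded below and has compact resolvent. We verify Fattorini's criterion (see [18]) for the modes that do not decay.

**Lemma 8.** Let $R>0$ and $\mu\ge0$. If $\mathcal L(\Phi,\psi)=-\mu(\Phi,\psi)$ and $\psi|_\Gamma=0$, then $\Phi=\psi=0$.

*Proof.* We may take $\Phi,\psi$ real. As in (4.1), $(\mu-\Delta)\psi=\partial_1\Phi$ on $\mathbb R^2$. The function $h(x_2)=\int\psi\,dx_1$ is compactly supported and satisfies $h''=\mu h$, so it vanishes.

Hence $w=\int_{-\infty}^{x_1}\psi$ has compact support and satisfies $(\mu-\Delta)w=\Phi$. In particular $w\in H^4(\mathbb R^2)$. It is analytic in the connected exterior of $\overline\Omega$, so it vanishes there.

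The first component of the eigenvalue equation reads

$$p(\Delta\Phi,\Delta\Psi)+\mu(\nabla\Phi,\nabla\Psi)=R(\partial_1w,\partial_1\Psi)\qquad(\Psi\in H_0^2).$$

Take $\Psi=x\cdot\nabla w$. For a homogeneous constant-coefficient operator $Q$ of order $j\le3$ in the plane, $(Qw,Q\Psi)=(j-1)\|Qw\|^2$. So the term containing $R$ vanishes, and we are left with

$$2p\|\nabla\Delta w\|^2+(p+1)\mu\|\Delta w\|^2=0 .$$

Thus $w=0$. ∎

**Linear contraction.** We claim that for every $R$ there are $T,C$ such that each $Z_0$ has a control with
$$\|u\|_{L^\infty}\le C\|Z_0\|,\qquad\|Z_{\rm lin}(T)\|\le\tfrac14\|Z_0\|.$$
For $R\le0$, take $u=0$.

For $R>0$, let $V$ be the finite-dimensional sum of the eigenspaces of $\mathcal L$ with eigenvalue $\le0$. By Lemma 8 and the independence of exponentials, the map $v(0)\mapsto\psi|_{(0,1)\times\Gamma}$ is injective on $V$. By (2.3), a control of size $C\|Z_0\|$ makes $Z_{\rm lin}(1)$ orthogonal to $V$. The free solution then decays at a fixed exponential rate, which proves the claim.

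**Local stabilization.** By (2.1), the same control gives $\|Z(T)\|\le\frac12\|Z_0\|$ for $(N_{R'})$, provided $\|Z_0\|$ and $|R'-R|$ are small enough. Repeating this step gives exponential convergence with a bounded control. By compactness, a single radius $\rho>0$ of admissible initial states works for all $R'$ between $0$ and the target value $R$.

**Global steering.** We move along the equilibria, in the spirit of Coron and Trélat [19]. Choose finitely many values $0=R_0,\dots,R_N=R$ such that consecutive temperatures $\theta_*-R_jx_2$ are within $\rho/2$ in $L^2$.

The first equilibrium attracts every solution, by Section 2.1. Once the state is within $\rho/2$ of one equilibrium, switch to the control that stabilizes the next. This proves Theorem 2.

For Theorem 1(b), follow this control until the state is close enough to the target, and then apply Theorem 1(a) with $T=1$. If $R\le0$, simply keep the boundary datum equal to $\bar u$ until the state is as close as desired. The final correction is then as small as desired. ∎

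## 7. Proof of Theorem 3

Take the unit disc; the construction scales to any radius. Let $k_j$ be the positive zeros of the Bessel function $J_1$, and put

$$\lambda_j=k_j^2,\qquad\Phi_j(x)=\frac{J_0(k_j|x|)}{J_0(k_j)}-1 .$$

Then $\Phi_j\in H_0^2$ and $-\Delta\Phi_j=\lambda_j(\Phi_j+1)$ in $\Omega$. So $A\Phi_j=\lambda_j\Phi_j$ by (2.2).

For $l\ne j$, put $p=\lambda_l/\lambda_j$ and $w=\Phi_j/\lambda_j-\Phi_l/\lambda_l$. Then $-\Delta w=\Phi_j-\Phi_l$, so the extension of $w$ by zero lies in $H^4(\mathbb R^2)$. Also $(-\Delta-\lambda_l)w=(1-p)\Phi_j$. Therefore

$$v=\big((1-p)\Phi_j,\ \partial_1w\big)$$

satisfies $\mathcal Lv=\lambda_lv$, and its temperature vanishes on $\Gamma$. These values of $p$ are dense in $(0,\infty)$, since $k_j\sim\pi j$.

For $N\in\mathbb N$, let $\mathcal G_N$ be the set of $p$ for which $\|v(N)\|\le N\|\psi\|_{L^2((0,N)\times\Gamma)}$ holds for all adjoint solutions. Solutions depend continuously on $p$, so $\mathcal G_N$ is closed. It misses the dense set above, so it is nowhere dense.

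By duality, null controllability of $(L_0)$ in some time, with $L^2$ controls, implies $p\in\bigcup_N\mathcal G_N$. By Baire's theorem, the complement of this union is a dense $G_\delta$.

Finally, suppose that the nonlinear conclusion of Theorem 1(a) holds for some $p$. Apply it to the data $\epsilon Z_0$, obtaining controls $u_\epsilon=O(\epsilon)$. By (2.1), any weak-$*$ limit of $u_\epsilon/\epsilon$ is a null control for $(L_0)$ with data $Z_0$. Hence $p\in\bigcup_N\mathcal G_N$. ∎

## References

1. W. Gong, D. Liang, X. Luo, C. Ye, *Analysis of Robin-boundary control for the Boussinesq equations*, arXiv:2603.01600.
2. A. Fursikov, O. Imanuvilov, *Local exact boundary controllability of the Boussinesq equation*, SIAM J. Control Optim. 36 (1998).
3. E. Fernández-Cara, S. Guerrero, O. Imanuvilov, J.-P. Puel, SIAM J. Control Optim. 45 (2006).
4. N. Carreño, Math. Control Relat. Fields 2 (2012).
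5. V. Hernández-Santamaría, *A Lebeau–Robbiano approach to the controllability of the Boussinesq system with a reduced number of controls*, arXiv:2608.12815.
6. V. Nersesyan, M. Rissel, arXiv:2404.09903; M. Rissel, arXiv:2411.02200.
7. K. Le Balc'h, *Approximate controllability of the linearized Boussinesq system in a two dimensional channel*, arXiv:1912.12245.
8. I. Lasiecka, B. Priyasad, R. Triggiani, arXiv:2202.03262.
9. M. Krstic, E. Lavretsky, *Rayleigh–Bénard stabilization by Fredholm backstepping*, arXiv:2610.15943.
10. J. Tang, H. Bau, Phys. Rev. Lett. 70 (1993); A. Or, L. Cortelezzi, J. Speyer, J. Fluid Mech. 437 (2001).
11. E. Fernández-Cara, M. González-Burgos, L. de Teresa, J. Funct. Anal. 259 (2010); F. Ammar Khodja, A. Benabdallah, M. González-Burgos, L. de Teresa, J. Funct. Anal. 267 (2014).
12. F. Alabau-Boussouira, M. Léautaud, J. Math. Pures Appl. 99 (2013); F. Boyer, G. Olive, Ann. Inst. Fourier 74 (2024).
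13. Yu. Netrusov, Yu. Safarov, *Weyl asymptotic formula for the Laplacian on domains with rough boundaries*, Comm. Math. Phys. 253 (2005).
14. F. Nazarov, *Local estimates for exponential polynomials and their applications to inequalities of the uncertainty principle type*, Algebra i Analiz 5 (1993).
15. N. Burq, M. Zworski, *Geometric control in the presence of a black box*, J. Amer. Math. Soc. 17 (2004).
16. L. Miller, Discrete Contin. Dyn. Syst. Ser. B 14 (2010).
17. Y. Liu, T. Takahashi, M. Tucsnak, ESAIM Control Optim. Calc. Var. 19 (2013).
18. M. Badra, T. Takahashi, ESAIM Control Optim. Calc. Var. 20 (2014).
19. J.-M. Coron, E. Trélat, SIAM J. Control Optim. 43 (2004).
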